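\documentclass[10pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Erg}{Erg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\id}{id}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dbar}{\bar{d}}
\newcommand{\fbar}{\bar{f}}
\newcommand{\cK}{\mathcal{K}}

\title{On the isomorphism problem within a Kakutani equivalence class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
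We answer a question of Rodriguez Hertz, who asked whether Kakutani equivalence classes are Borel and how complicated the isomorphism relation on such a class is. Every class is Borel, and the complexity depends on the class. On every class of positive entropy it is as high as possible: conjugacy of arbitrary measure-preserving automorphisms Borel reduces to isomorphism of towers over a single member of the class. The complexity is also maximal on the class of irrational rotations. On the other hand, we construct a zero entropy class on which isomorphism is Borel. There, two towers are isomorphic exactly when their height functions are cohomologous.
\end{abstract}

\maketitle

\section{Introduction}

Ergodic theory has two classical ways of saying that systems are the same. Two measure-preserving automorphisms are \emph{isomorphic} if a measure-preserving change of coordinates turns one into the other. Two ergodic automorphisms are \emph{Kakutani equivalent} \cite{Kak43} if they have isomorphic first return maps to some sets of positive measure. The second relation is much coarser, as it retains the order of points along orbits and forgets the speed at which they are visited.

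This suggests splitting the isomorphism problem in two. First one determines the Kakutani class of a system, and then one identifies the system inside its class. The second step looks quite concrete. Every member of the class of $T$ is isomorphic to a tower $T^f$, where $f$ is an integrable height function with values in the nonnegative integers. Cohomologous heights give isomorphic towers, and the task is to describe the remaining isomorphisms. Can this be done? Is it any easier than the original problem?

Descriptive set theory makes such questions precise. Hjorth \cite{Hjo01} proved that isomorphism of automorphisms is a complete analytic relation, and in particular is not Borel. Foreman, Rudolph and Weiss \cite{FRW11} proved the same for ergodic automorphisms. The first of our two steps was settled by Gerber and Kunde \cite{GK25}: Kakutani equivalence is complete analytic as well. The second step is the subject of a question of Rodriguez Hertz \cite[Question 2.7]{BCF23}. He asked whether individual Kakutani classes are Borel and, if they are, what the complexity of isomorphism on a class is. Our main result answers this question.

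\begin{theorem}[Theorems \ref{thm:borel}, \ref{thm:reduction} and \ref{thm:tame} combined]\label{thm:main}
Let $\Aut$ be the Polish group of measure-preserving automorphisms of the unit interval.
\begin{enumerate}
\item\label{main:1} Every Kakutani class of ergodic automorphisms is a Borel subset of $\Aut$.
\item\label{main:2} Let $\cK$ be any Kakutani class of positive (finite or infinite) entropy, or the class of irrational rotations. There is a Borel map $\Theta\colon\Aut\to\cK$ such that $T$ and $S$ are isomorphic if and only if $\Theta(T)$ and $\Theta(S)$ are isomorphic.
\item\label{main:3} There is an ergodic automorphism $T$ of zero entropy such that $T^f$ and $T^g$ are isomorphic if and only if $f-g$ is a coboundary. Isomorphism on the Kakutani class of $T$ is a Borel relation.
\end{enumerate}
\end{theorem}

Thus, in positive entropy, knowing the Kakutani class never simplifies the isomorphism problem. The whole problem, non-ergodic systems included, is already present among the towers over any one system. In zero entropy both behaviours occur, and by part \eqref{main:3} the entropy assumption in part \eqref{main:2} cannot be dropped.

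To prove part \eqref{main:2} we encode an arbitrary automorphism $T$ in a zero entropy extension $\Phi_T$ of the dyadic odometer. Its fibre carries infinitely many independent copies of $T$, which the dynamics keeps permuting. We show that $T$ can be recovered from $\Phi_T$. We also show that observing $\Phi_T$ at the times when a fair coin shows heads produces a Bernoulli shift, whatever $T$ was. The weak Pinsker theorem then allows us to place $\Phi_T$ as the Pinsker factor of a tower over a fixed member of $\cK$. For part \eqref{main:3} we build a system out of random words which have no long common subsequences other than the obvious ones.

\subsection{Related results}
The theorem of \cite{GK25} has been extended to weakly mixing systems \cite{Kun23}, to K-automorphisms \cite{GK23} and to mixing systems of zero entropy \cite{GK25b}. These results hold simultaneously for isomorphism and for Kakutani equivalence, and they do not address isomorphism inside one class. It has long been known that a single class may be rich: see, for example, Hoffman's counterexample machine for loosely Bernoulli K-automorphisms \cite{Hof99}. We know of no earlier anti-classification result valid in every class of positive entropy. The Borel property of the class of rotations is suggested in \cite{BCF23} as a consequence of its $\fbar$ characterisation \cite{Fel76,Kat77}.

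Several of our tools are familiar. Skew products over a coin-tossing process were used by Feldman \cite{Fel76} to pass from zero entropy to K-automorphisms. The way an ergodic cocycle constrains isomorphisms of extensions is known from the theory of Rokhlin extensions \cite{DL05}. We also use the triviality of the centraliser of the Thue--Morse system modulo its powers and the flip \cite{dJ77}.

The closest result to part \eqref{main:3} is due to Lindenstrauss and Wei \cite{LW25}. They proved that, for ergodic unipotent flows on quotients of semisimple groups which are not loosely Kronecker, every even Kakutani equivalence is cohomologous to an isomorphism. Our example is an elementary symbolic counterpart, with no symmetries at all, and we do not use their theorem. Its inductive estimate for subwords follows the pattern of the $\fbar$ estimates in \cite{Fel76,ORW82,GK25}.

\subsection{Organisation of the paper}
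In Section \ref{sec:basic} we fix notation and state the results that we quote. The three parts of Theorem \ref{thm:main} are proved in Sections \ref{sec:borel}, \ref{sec:max} and \ref{sec:rigid}, respectively. Section \ref{sec:appl} lists some consequences. A computation with the Thue--Morse cocycle is deferred to the appendix.

\section{Basic definitions and notation}\label{sec:basic}

We write $\N=\{1,2,\ldots\}$, $\N_0=\N\cup\{0\}$ and $C_2=\Z/2\Z$. Entropy is measured in bits. The distance between probability distributions is total variation, $\sup_E|p(E)-q(E)|$.

\subsection{Ergodic theory}
All probability spaces are standard, and an \textbf{automorphism} is an invertible measure-preserving map. Let $(Y,\nu)$ be the unit interval with Lebesgue measure. We give $\Aut=\Aut(Y,\nu)$ the weak topology and write $\Erg$ for the $G_\delta$ set of its ergodic elements. An automorphism of another nonatomic space is regarded as an element of $\Aut$ through a fixed identification of that space with $Y$. Isomorphism is denoted by $\cong$.

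Let $T$ be an ergodic automorphism of $(X,\mu)$. If $\mu(A)>0$, then $T_A$ denotes the \textbf{induced map} (first return map) on $A$, with the normalised measure. The \textbf{Kakutani class} $[T]$ consists of all $S\in\Erg$ such that $S_B\cong T_A$ for some sets $A,B$ of positive measure. By Abramov's formula, having zero, positive finite, or infinite entropy is a property of the class.

A \textbf{height function} is an integrable function $f\colon X\to\N_0$ which is not almost everywhere zero. The \textbf{tower} $T^f$ acts on $X^f=\{(x,i):0\le i<f(x)\}$, with the normalised restriction of the product of $\mu$ and counting measure. It sends $(x,i)$ to $(x,i+1)$ if $i+1<f(x)$. Otherwise it sends $(x,i)$ to $(T^rx,0)$, where $r\ge1$ is least with $f(T^rx)>0$. Every ergodic automorphism is a tower over each of its induced maps, so $S\in[T]$ if and only if $S\cong T^f$ for some $f$. A \textbf{coboundary} is a function $u\circ T-u$ with $u\colon X\to\Z$ measurable.

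The \textbf{loosely Bernoulli} property is a Kakutani invariant, holds for Bernoulli shifts, and passes to factors. The aperiodic loosely Bernoulli systems of zero entropy form a single class, which contains the irrational rotations \cite{Kat77,ORW82}. Its members are called \textbf{loosely Kronecker}.

\subsection{Bernoulli shifts}
A \textbf{process} $(R,\mathcal P)$ is an automorphism together with a finite partition. It is \textbf{Bernoulli} if the factor it generates is isomorphic to a Bernoulli shift. We write $\dbar$ for Ornstein's distance between processes. We shall use the following results.

\begin{theorem}\label{thm:facts}
\leavevmode
\begin{enumerate}
\item\label{f:orn} (Ornstein \cite{Orn74}.) Bernoulli shifts of equal entropy are isomorphic. Factors of Bernoulli shifts are Bernoulli, and $\dbar$-limits of Bernoulli processes are Bernoulli. If $(R,\mathcal P_j)$ is Bernoulli for an increasing generating sequence of partitions $\mathcal P_j$, then $R$ is Bernoulli.
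\item\label{f:fd} (Ornstein \cite{Orn74}.) Every Bernoulli process is finitely determined. That is, for each $\eps>0$ there are $\ell\in\N$ and $\delta>0$ such that every ergodic process on the same alphabet, whose entropy and $\ell$-block distribution are within $\delta$ of those of the given process, is within $\eps$ of it in $\dbar$.
\item\label{f:rud} (Rudolph \cite{Rud78}.) A weakly mixing extension of a finite entropy Bernoulli shift by a compact metrisable group is Bernoulli.
\item\label{f:mei} (Meilijson \cite{Mei74}.) Let $\xi=(\xi_i)_{i\in\Z}$ be i.i.d.\ integers taking two consecutive values with positive probability, let $\sigma$ be the shift, and let $Z$ be ergodic. Then $(\xi,z)\mapsto(\sigma\xi,Z^{\xi_0}z)$ is a K-automorphism.
\item\label{f:aus} (Austin \cite{Aus18}.) For each $\eps>0$, every ergodic automorphism is isomorphic to the product of a Bernoulli shift and an automorphism of entropy less than $\eps$.
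\item\label{f:pin} (See \cite{Gla03}.) If $K$ is a K-automorphism and $Z$ is ergodic of zero entropy, then $K\times Z$ is ergodic and its Pinsker factor is $Z$.
\end{enumerate}
\end{theorem}

\subsection{Descriptive set theory}
A \textbf{Borel reduction} of an equivalence relation $E$ to an equivalence relation $F$ is a Borel map $\Theta$ such that $xEy$ if and only if $\Theta(x)F\Theta(y)$. A set is Borel if it and its complement are both analytic (Souslin), and countable-to-one Borel maps send Borel sets to Borel sets (Lusin--Novikov); see \cite{Kec95}.

We also need the following theorem of Burgess \cite{Bur79} (see \cite[Section 5.4]{Gao09}). Suppose that the orbits of a Borel action of a Polish group on a standard Borel space are exactly the nonempty fibres of a Borel map into a standard Borel space. Then some Borel set meets every orbit in exactly one point.

\section{Kakutani classes are Borel}\label{sec:borel}

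We first describe Kakutani equivalence without choosing sets. Equip $W=Y\times\Q$ with a probability measure equivalent to the product of $\nu$ and counting measure. Let $\mathcal N$ be the Polish group of nonsingular automorphisms of $W$, with the weak topology.

For $T\in\Erg$, the group $\Z\times\Q$ acts on $W$ by $(n,q)_T(y,q')=(T^ny,q+q')$. The action is free almost everywhere, so the lexicographic order on $\Z\times\Q$ orders its orbits. Let $\Delta$ be the set of positive elements of $\Z\times\Q$. We say that $\theta\in\mathcal N$ is \textbf{monotone from $T$ to $S$} if it maps almost every orbit of the action defined by $T$ onto an orbit of the action defined by $S$, preserving the order.

\begin{lemma}\label{lem:monotone}
We have $S\in[T]$ if and only if there is a monotone map from $T$ to $S$.
\end{lemma}

\begin{proof}
Let $\psi$ be an isomorphism from $T_A$ to $S_B$. Any two countable dense linear orders without endpoints are isomorphic. Hence, for all $r,r'\in\N$, we may fix an increasing bijection from $\{0,\ldots,r-1\}\times\Q$ onto $\{0,\ldots,r'-1\}\times\Q$. If $y\in A$ has return time $r$ and $\psi y$ has return time $r'$, use this bijection to map $\{T^iy:0\le i<r\}\times\Q$ onto $\{S^i\psi y:0\le i<r'\}\times\Q$. The resulting map is monotone.

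Conversely, let $\theta$ be monotone. For some $q$, the set $A=\{y:\theta(y,0)\in Y\times\{q\}\}$ has positive measure. Writing $\theta(y,0)=(\psi y,q)$ and $B=\psi(A)$, we get a nonsingular bijection $\psi\colon A\to B$ with $\psi T_A=S_B\psi$. By ergodicity it preserves the normalised measures.
\end{proof}

\begin{theorem}\label{thm:borel}
For every $T\in\Erg$, the class $[T]$ is Borel.
\end{theorem}

\begin{proof}
Let $M$ be the set of $(S,\theta)\in\Erg\times\mathcal N$ such that $\theta$ is monotone from $T$ to $S$. A pair belongs to $M$ if and only if, for each $\lambda\in\Delta$, the set
\[
\bigcup_{\lambda'\in\Delta}\{w:\theta(\lambda_Tw)=\lambda'_S\theta(w)\}
\]
has full measure, and the same is true with $(T,S,\theta)$ replaced by $(S,T,\theta^{-1})$. Hence $M$ is Borel.

The normaliser of the orbit equivalence relation of the action defined by $T$ is a Polish group. A sequence $\theta_k$ converges to $\theta$ in this group when it converges in $\mathcal N$ and $\theta_kg\theta_k^{-1}\to\theta g\theta^{-1}$ in the uniform topology for every $g$ in the full group \cite{Dan95}. Let $\Gamma$ be the group of monotone maps from $T$ to itself. It consists of those $\theta$ in the normaliser for which every $\theta\lambda_T\theta^{-1}$, $\lambda\in\Delta$, moves almost every point forwards. This is a closed condition, so $\Gamma$ is Polish.

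The formula $\gamma\cdot(S,\theta)=(S,\theta\gamma^{-1})$ defines a Borel action of $\Gamma$ on $M$. Its orbits are the nonempty fibres of the projection $M\to\Erg$. By the theorem of Burgess, they have a Borel transversal. The projection is injective on this transversal and maps it onto $[T]$, by Lemma \ref{lem:monotone}. Therefore $[T]$ is Borel.
\end{proof}

\begin{corollary}\label{cor:heights}
Isomorphism on $[T]$ is Borel if and only if $\{(f,g):T^f\cong T^g\}$ is a Borel set of pairs of height functions.
\end{corollary}

\begin{proof}
Laying the levels of a tower side by side and applying the distribution function of the measure identifies its space with $Y$. This makes $f\mapsto T^f$ a Borel map into $[T]$, which gives one implication. For the other, note that $S,S'\in[T]$ are not isomorphic if and only if there are $f,g$ with $S\cong T^f$, $S'\cong T^g$ and $T^f\not\cong T^g$. If the relation on height functions is Borel, this condition is analytic. Isomorphism is analytic too, so Souslin's theorem applies.
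\end{proof}

\section{Classes of maximal complexity}\label{sec:max}

\subsection{Product cocycles}
Let $\Omega=\{0,1\}^{\N_0}$ be the group of dyadic integers with Haar measure. Given a sequence $\gamma=(\gamma_k)_{k\ge0}$ in a countable group $G$, put
\[
\Pi_k(x)=\gamma_0^{x_0}\gamma_1^{x_1}\cdots\gamma_{k-1}^{x_{k-1}}.
\]
If $x$ and $x'$ agree from the $k$-th digit onwards, set $c(x',x)=\Pi_k(x')\Pi_k(x)^{-1}$. This does not depend on $k$ and defines a cocycle on the tail relation. Off a countable set, the tail relation is the orbit relation of the odometer $x\mapsto x+1$. A measure-preserving action of $G$ on a space $V$ gives the \textbf{skew product}
\[
(x,v)\mapsto(x+1,c(x+1,x)v).
\]

\begin{definition}\label{def:rich}
The sequence $\gamma$ is \textbf{rich} if $G$ is generated by elements $g$ having one of the following properties.
\begin{enumerate}
\item[(a)] The element $g$ is central and $\gamma_k=g$ for infinitely many $k$.
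\item[(b)] For every $\eps>0$ there are arbitrarily large $k$ for which the following holds. For some $k'>k$ and some finite subgroup $H$ containing all the elements $\Pi_k(x)^{-1}g\Pi_k(x)$, the distribution of $\gamma_k^{x_k}\cdots\gamma_{k'-1}^{x_{k'-1}}$ is within $\eps$ of the uniform distribution on $H$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:rich}
Let $\gamma$ be rich, and let $G$ act by homeomorphisms on a separable metric space $E$. If $\Psi\colon\Omega\to E$ is measurable and $\Psi(x+1)=c(x+1,x)\Psi(x)$ almost everywhere, then $\Psi$ is almost everywhere equal to a single point fixed by $G$.
\end{lemma}

\begin{proof}
Let $g$ satisfy (a) or (b). We claim that there are random pairs $(x,x')$ of tail equivalent points, each with Haar distribution, whose first $k$ digits agree and for which $c(x',x)\in\{g,g^{-1}\}$ with probability at least $1-2\eps$. Here $k$ can be arbitrarily large and $\eps$ arbitrarily small.

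In case (a), change one digit $k$ with $\gamma_k=g$. In case (b), let the digits outside $[k,k')$ agree, and let $\beta,\beta'$ be the products over $[k,k')$ for $x$ and $x'$. Given the first $k$ digits, the element $h=\Pi_k(x)^{-1}g\Pi_k(x)$ belongs to $H$, so the distributions of $\beta'$ and $h\beta$ are within $2\eps$ of each other. Couple the digits in $[k,k')$ so that $\beta'=h\beta$ with probability at least $1-2\eps$. On this event $c(x',x)=g$, which proves the claim.

By Lusin's theorem, the distance between $\Psi(x)$ and $\Psi(x')=c(x',x)\Psi(x)$ tends to zero in probability as $k\to\infty$. Hence $g$ fixes $\Psi(x)$ for almost every $x$. It follows that $G$ fixes $\Psi(x)$. So $\Psi(x+1)=\Psi(x)$ almost everywhere, and $\Psi$ is constant.
\end{proof}

Applying the lemma with $E=L^2(V)$, we see that the skew product is ergodic whenever $\gamma$ is rich and $G$ acts ergodically on $V$.

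\subsection{The construction}
Let $\sigma$ be the shift on the space $\Xi$ of i.i.d.\ sequences $\xi=(\xi_i)_{i\in\Z}$ in which $\xi_0=j$ with probability $2^{-j}$ for $j\in\N$. Its entropy is $2$. Fix a finite generator $\mathcal G$ for $\sigma$. For an ergodic automorphism $Z$, define
\[
\widehat Z(\xi,z)=(\sigma\xi,Z^{\xi_0}z).
\]
This is a K-automorphism by Theorem \ref{thm:facts}\eqref{f:mei}. It is isomorphic to the map induced by the product of the fair coin shift and $Z$ on the event that the current toss is $1$. By Abramov's formula, $\widehat Z$ has entropy $2$ whenever $Z$ has zero entropy.

From now on $G=C_2\times\Z\times\Sym$, where $\Sym$ is the group of finitely supported permutations of $\N$. Put
\[
\kappa=(1,0,\id),\quad \tau=(1,1,\id),\quad r_n=n^{n+3},\quad H_n=C_2\times\{0\}\times\Sym(r_n).
\]
For $g\in G$, let $\bar g$ be obtained by replacing the $\Z$-coordinate of $g$ with $0$. The \textbf{$n$-th list} is a fixed enumeration of the elements $(1,0,\pi)$ with $\pi\in\Sym(r_n)$. It contains $\kappa$. The product of a random subset of this list takes every value in $H_n$ with positive probability. Hence the random product over many repetitions of the list is nearly uniform on $H_n$.

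We define $0=k_0<k_1<\cdots$ and a sequence $\gamma$ in $G$ by induction. Suppose that $\gamma_k$ is known for $k<k_{n-1}$, and put $\gamma_{k_{n-1}}=\tau$. Let $\gamma^{(n)}$ be the sequence in $H_n$ which starts with $\bar\gamma_0,\ldots,\bar\gamma_{k_{n-1}}$ and then repeats the $n$-th list forever. It is rich, because every element of $H_n$ satisfies (b). Let $D_n$ be the associated skew product on $\Omega\times H_n$, where $H_n$ acts on itself by left multiplication. Then $D_n$ is ergodic and has zero entropy.

The K-automorphism $\widehat D_n$ is obtained from $\sigma$ by two compact group extensions, first by $\Omega$ and then by $H_n$. By Theorem \ref{thm:facts}\eqref{f:rud}, it is Bernoulli. Let $\mathcal P_n$ be the partition of $\Xi\times\Omega\times H_n$ which records the atom of $\mathcal G$, the first $k_{n-1}+1$ digits of $x$, and the element of $H_n$. The process $(\widehat D_n,\mathcal P_n)$ has entropy $2$. Let $\ell_n$ and $\delta_n$ be given by Theorem \ref{thm:facts}\eqref{f:fd} for this process and $\eps=1/n$.

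We let $\gamma_k=\gamma^{(n)}_k$ for $k_{n-1}<k<k_n$. Here $k_n$ is chosen so that these terms form a whole positive number of repetitions of the $n$-th list, their random product is within $1/n$ of the uniform distribution on $H_n$, and
\begin{equation}\label{eq:kn}
2\ell_n2^{-k_n}<\delta_n.
\end{equation}
This completes the induction. The sequence $\gamma$ is rich, since $\kappa$ and $\tau$ satisfy (a) and every $(0,0,\pi)$ satisfies (b).

So far nothing has depended on a choice of automorphism. Given any $T\in\Aut$, let $G$ act on $V=C_2\times Y^{\N}$, with the product measure, by
\[
(e,m,\pi)(s,y)=\bigl(s+e,\,(T^my_{\pi^{-1}(i)})_{i\in\N}\bigr).
\]
We define $\Phi_T$ to be the skew product on $\Omega\times V$ given by $\gamma$ and this action. The action is ergodic by the Hewitt--Savage law, so $\Phi_T$ is ergodic. Clearly, the map $T\mapsto\Phi_T$ is Borel.

\subsection{Random sampling}
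The next proposition is the main step. Its proof shows that, over long stretches of time, $\Phi_T$ looks like a colouring of the fixed system $D_n$. We use independent copies of $T$ because the law of large numbers then holds at a rate which does not depend on $T$.

\begin{proposition}\label{prop:bernoulli}
For every $T\in\Aut$, the automorphism $\Phi_T$ has zero entropy and $\widehat\Phi_T\cong\sigma$.
\end{proposition}

\begin{proof}
Fix $j\in\N$ and a finite partition $\mathcal Q$ of $Y$. Let $\mathcal A$ be the partition of $\Omega\times V$ which records the first $j$ digits of $x$, the coordinate $s$, and the atoms $\mathcal Q(y_1),\ldots,\mathcal Q(y_j)$. There is an increasing generating sequence of partitions of this form. Take $n\ge\max\{j,|\mathcal Q|\}$.

Each orbit splits into \emph{blocks} of $2^{k_n}$ consecutive points, on which the digits $x_k$ with $k\ge k_n$ are constant. For a point $(x,s,y)$, put
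\[
(s^*,y^*)=\Pi_{k_n}(x)^{-1}(s,y).
\]
This pair is constant along blocks, is independent of $x$, and has the product distribution on $V$. Write $\Pi_{k_n}(x)=(e(x),m(x),\rho(x))$. Then $\rho(x)\in\Sym(r_n)$, and $m(x)\in\{0,\ldots,n\}$ depends only on the first $k_{n-1}+1$ digits.

The \emph{colour} of a point $u\in Y$ is $(\mathcal Q(T^iu))_{i=0}^n$. There are at most $n^{n+1}$ colours. Let $\chi$ be the word formed by the colours of $y^*_1,\ldots,y^*_{r_n}$. Permutations act on such words by $(\pi\chi)_i=\chi_{\pi^{-1}(i)}$. We have
\begin{equation}\label{eq:read}
\mathcal Q(y_i)\ \text{is entry number $m(x)$ of the colour}\ (\rho(x)\chi)_i\qquad(i\le r_n).
\end{equation}
Thus the $\mathcal A$-name of a block is determined by $s^*$ and $\chi$. An orbit segment of length $2^{k_n}$ meets at most two blocks, so its $\mathcal A$-name has entropy at most
\[
k_n+2\bigl(1+r_n(n+1)\log_2 n\bigr).
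\]
Since $k_n\ge r_n!$, this is $o(2^{k_n})$. Hence $\Phi_T$ has zero entropy, and $\widehat\Phi_T$ has entropy $2$.

The letters of $\chi$ are i.i.d. By the Cauchy--Schwarz inequality, the expected distance between the empirical distributions of two independent copies of $\chi$ is at most $(n^{n+1}/r_n)^{1/2}=1/n$. The distance between the empirical distributions of two words equals the least normalised Hamming distance between one word and a permutation of the other. So there is a fixed word $a$ for which the expected value of
\[
\min_{\pi\in\Sym(r_n)}\frac1{r_n}\,\bigl|\{i:\chi_i\ne(\pi a)_i\}\bigr|
\]
is at most $1/n$. Choose $\pi^*$ uniformly among the minimisers, using the coordinate $y^*_{r_n+1}$ as the source of randomness. Then $\pi^*$ is a function of $y^*$.

For each $\rho\in\Sym(r_n)$, the pairs $(\chi,\pi^*)$ and $(\rho\chi,\rho\pi^*)$ have the same distribution. It follows that $\pi^*$ is uniform on $\Sym(r_n)$. It also follows that, for each $i\le r_n$,
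\begin{equation}\label{eq:error}
(\rho(x)\chi)_i\ne(\rho(x)\pi^*a)_i\quad\text{with probability at most }1/n.
\end{equation}

Define $\Lambda\colon\Omega\times V\to\Omega\times H_n$ by
\[
\Lambda(x,s,y)=\bigl(x,\ \overline{\Pi_{k_n}(x)}\,(s^*,0,\pi^*)\bigr)=\bigl(x,(s,0,\rho(x)\pi^*)\bigr).
\]
The element $(s^*,0,\pi^*)$ is uniform on $H_n$ and independent of $x$, so $\Lambda$ is measure-preserving. This element is constant along blocks, and $\bar\gamma_k=\gamma^{(n)}_k$ for $k<k_n$. Therefore $\Lambda\Phi_T=D_n\Lambda$ except at the last point of each block.

Let $\mathcal P_n'=(\id\times\Lambda)^{-1}\mathcal P_n$. In $\ell_n$ steps, $\widehat\Phi_T$ advances $\Phi_T$ by $2\ell_n$ steps on average. So it crosses the end of a block with probability at most $2\ell_n2^{-k_n}$. By \eqref{eq:kn}, the $\ell_n$-block distributions of $(\widehat\Phi_T,\mathcal P'_n)$ and $(\widehat D_n,\mathcal P_n)$ are within $\delta_n$ of each other. Both processes are ergodic. Both have entropy exactly $2$, because their partitions refine $\mathcal G$. By the choice of $\ell_n$ and $\delta_n$, they are within $1/n$ in $\dbar$.

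By \eqref{eq:read} and \eqref{eq:error}, the atom of $\mathcal G\vee\mathcal A$ is a fixed function of the atom of $\mathcal P_n'$ outside a set of measure at most $j/n$. Applying this function to both processes, we find that $(\widehat\Phi_T,\mathcal G\vee\mathcal A)$ is within $(j+1)/n$ in $\dbar$ of a factor of the Bernoulli shift $\widehat D_n$. Letting $n\to\infty$, we conclude from Theorem \ref{thm:facts}\eqref{f:orn} that this process is Bernoulli. By the same result, $\widehat\Phi_T$ is Bernoulli and isomorphic to $\sigma$.
\end{proof}

\subsection{Recovering the automorphism}
Every $\gamma_k$ has $C_2$-coordinate $1$. Hence the $C_2$-coordinate of $c(x+1,x)$ is the parity $\varphi(x)$ of the number of digits in which $x$ and $x+1$ differ. This is the Thue--Morse cocycle. The following lemma is known (compare \cite{dJ77}), and we prove it in the appendix.

\begin{lemma}\label{lem:morse}
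Let $F\colon\Omega\to\mathbb C$ be measurable and not almost everywhere zero.
\begin{enumerate}
\item\label{m:1} There is no constant $\lambda$ with $|\lambda|=1$ such that $F(x+1)=\lambda(-1)^{\varphi(x)}F(x)$ almost everywhere.
\item\label{m:2} If $a\in\Omega$ and $F(x+1)=(-1)^{\varphi(x+a)+\varphi(x)}F(x)$ almost everywhere, then $a\in\Z$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:twist}
Let $F\in L^2(\Omega\times V)$ satisfy $F\circ\Phi_T=u(x)F$, where $|u|=1$. Then $F=F_0(x)+(-1)^sF_1(x)$, where
\[
F_0(x+1)=u(x)F_0(x)\quad\text{and}\quad F_1(x+1)=(-1)^{\varphi(x)}u(x)F_1(x).
\]
\end{lemma}

\begin{proof}
Write $F=F_0(x,y)+(-1)^sF_1(x,y)$. For $i=0,1$ we have
\[
F_i(x+1,c(x+1,x)y)=(-1)^{i\varphi(x)}u(x)F_i(x,y),
\]
where $C_2$ acts trivially on $Y^\N$. The scalar factor cancels in the product
\[
\Psi(x)=F_i(x,\cdot)\otimes\overline{F_i(x,\cdot)}\in L^2(Y^\N\times Y^\N).
\]
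So Lemma \ref{lem:rich} applies to $\Psi$ and the diagonal action of $G$. In particular, $\Psi(x)$ is invariant under simultaneous permutations of the two sequences. By the Hewitt--Savage law it is a constant function, and therefore $F_i$ does not depend on $y$.
\end{proof}

\begin{proposition}\label{prop:recover}
For $T,S\in\Aut$, we have $\Phi_T\cong\Phi_S$ if and only if $T\cong S$.
\end{proposition}

\begin{proof}
An isomorphism from $T$ to $S$, applied in every coordinate of $Y^\N$, gives an isomorphism from $\Phi_T$ to $\Phi_S$.

Conversely, let $\theta$ be an isomorphism from $\Phi_T$ to $\Phi_S$. By Lemmas \ref{lem:twist} and \ref{lem:morse}\eqref{m:1}, the eigenfunctions of both systems depend only on $x$. So the odometer is their Kronecker factor, and $\theta$ acts on it as a translation $x\mapsto x+a$.

The function $F=(-1)^s\circ\theta$ satisfies $F\circ\Phi_T=(-1)^{\varphi(x+a)}F$. Decompose it as in Lemma \ref{lem:twist}. Lemma \ref{lem:morse}\eqref{m:1}, applied to $x\mapsto F_0(x-a)$, gives $F_0=0$. Then $F_1\neq0$, and Lemma \ref{lem:morse}\eqref{m:2} gives $a\in\Z$. Replacing $\theta$ by $\Phi_S^{-a}\theta$, we may assume that $a=0$.

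Now $\theta(x,v)=(x,\theta_xv)$ for a measurable family of automorphisms $\theta_x$ of $V$. Write $g_T$ and $g_S$ for the two actions of $g\in G$ on $V$. Then
\[
\theta_{x+1}=c(x+1,x)_S\;\theta_x\;c(x+1,x)_T^{-1}.
\]
Apply Lemma \ref{lem:rich} to the action $g\cdot\psi=g_S\psi g_T^{-1}$ on the Polish group of automorphisms of $V$. We obtain an automorphism $\psi$ of $V$ with $\psi g_T=g_S\psi$ for all $g\in G$.

Consider the subgroup of $G$ generated by $\kappa$ and the permutations fixing $1$. Its two actions on $V$ coincide. By the Hewitt--Savage law, its invariant $\sigma$-algebra is generated by the coordinate $y_1$. Hence $\psi$ preserves this $\sigma$-algebra and induces an automorphism of $Y$. On the coordinate $y_1$, the maps $\tau_T$ and $\tau_S$ act as $T$ and $S$. Thus $T\cong S$.
\end{proof}

\subsection{The reduction}

\begin{theorem}\label{thm:reduction}
Let $\cK$ be a Kakutani class of positive entropy, or the loosely Kronecker class. Then isomorphism on $\Aut$ is Borel reducible to isomorphism on $\cK$.
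\end{theorem}

\begin{proof}
By Proposition \ref{prop:bernoulli}, the product of $\Phi_T$ and the fair coin shift induces a Bernoulli shift. So this product and its factor $\Phi_T$ are loosely Bernoulli. Having zero entropy, $\Phi_T$ is loosely Kronecker. By Proposition \ref{prop:recover}, the map $T\mapsto\Phi_T$ is the required reduction for the loosely Kronecker class.

Now let $\cK$ have positive entropy. Inducing on a small set, we find $T_0\in\cK$ with entropy greater than $3$, possibly infinite. By Theorem \ref{thm:facts}\eqref{f:aus} and \eqref{f:orn}, we have $T_0\cong U\times\sigma$ for some ergodic $U$. Let $b\in\{0,1\}^\Z$ be a sequence of fair coin tosses, let $b'$ be its shift, and put
\[
K(b,u)=(b',U^{b_0}u),\qquad \Theta(T)=K\times\Phi_T.
\]
The map $\Theta$ is Borel, and $K$ is a K-automorphism by Theorem \ref{thm:facts}\eqref{f:mei}. So $\Theta(T)$ is ergodic and its Pinsker factor is $\Phi_T$. Together with Proposition \ref{prop:recover}, this shows that $\Theta(T)\cong\Theta(S)$ if and only if $T\cong S$.

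It remains to check that $\Theta(T)\in\cK$. Induce $\Theta(T)$ on the set $\{b_0=1\}$. The gaps between consecutive ones in $b$ form an element $\xi$ of $\Xi$. During one return, $U$ is applied exactly once and $\Phi_T$ is applied $\xi_0$ times. Hence the induced map is isomorphic to
\[
U\times\widehat\Phi_T\cong U\times\sigma\cong T_0,
\]
by Proposition \ref{prop:bernoulli}. Thus $\Theta(T)$ is a tower over $T_0$.
\end{proof}

\section{A class on which isomorphism is Borel}\label{sec:rigid}

The notation in this section is independent of that in Section \ref{sec:max}. We write $\LCS$ for the length of a longest common subsequence of two words.

\subsection{Random words}
We choose finite sets of \textbf{labels} $W_n$ and integers $p_n$ for $n\in\N$. Each $w\in W_{n+1}$ will have a \textbf{spelling} $(w(0),\ldots,w(p_n-1))\in W_n^{p_n}$. A \textbf{chain} is a set of pairs $(i,j)$ which is strictly increasing in both coordinates. A relation $L\subset W_n\times W_n$ is \textbf{sparse} if for each $u$ there are at most $n$ labels $u'$ with $(u,u')\in L$. The equality relation is sparse.

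\begin{lemma}\label{lem:words}
The labels and spellings can be chosen so that $p_n\ge2^{n+4}$ and the following holds for every $n$. If $L\subset W_n\times W_n$ is sparse and $w,w'\in W_{n+1}$, then every chain of pairs $(i,j)$ with
\[
(w(i),w'(j))\in L\quad\text{and}\quad(w,i)\ne(w',j)
\]
has at most $2^{-n}p_n$ elements.
\end{lemma}

\begin{proof}
Choose the sizes $N_n=|W_n|$ so that $(n/N_n)^{2^{-n}/3}\le1/8$. Choose all letters of all spellings independently and uniformly. Fix $L$, $w$, $w'$ and a chain of more than $2^{-n}p_n$ pairs with $(w,i)\ne(w',j)$.

Each pair involves two distinct random letters and shares a letter with at most two other pairs. So we can select at least a third of the pairs so that no two of them share a letter. Each selected pair satisfies the relation $L$ with probability at most $n/N_n$, independently of the others. Thus all pairs satisfy it with probability at most $8^{-p_n}$.

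There are at most $4^{p_n}$ chains. The total probability of failure is therefore at most $2^{N_n^2}N_{n+1}^22^{-p_n}$, which is less than $1$ when $p_n$ is large.
\end{proof}

Put $\ell_1=1$ and $\ell_{n+1}=p_n\ell_n$. Consider points $x=(z,x_1,x_2,\ldots)$, where $z\in\varprojlim\Z/\ell_n\Z$ and $x_n\in W_n^\Z$. The \textbf{$n$-blocks} of $x$ are the intervals $[t,t+\ell_n)$ with $z+t\equiv0\pmod{\ell_n}$. Let $X$ be the set of points satisfying two conditions for every $n$:
\begin{itemize}
\item the sequence $x_n$ is constant on each $n$-block, and its value is called the label of that block;
\item the labels of the $n$-blocks inside an $(n+1)$-block form the spelling of its label.
\end{itemize}
The set $X$ is nonempty and compact. Let $T$ add $1$ to $z$ and shift each $x_n$, and let $\mu$ be any ergodic $T$-invariant measure. The coordinate $z$ has Haar distribution, so $\mu$ is nonatomic.

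Let $P_n(x)=(z\bmod\ell_n,\,x_n(0))$. Each $P_n$ is a function of $P_{n+1}$. For almost every $x$ the blocks containing $0$ exhaust $\Z$, so the sequence $(P_n(x))_n$ determines $x$. For $m\le n$ and $u\in W_n$, let $u^{[m]}\in W_m^{\ell_n}$ be the word shown by $x_m$ on an $n$-block labelled $u$.

\begin{lemma}\label{lem:sep}
If $m\le n$ and $u,u'\in W_n$ are distinct, then $\LCS(u^{[m]},u'^{[m]})\le2^{4-m}\ell_n$.
\end{lemma}

\begin{proof}
Fix $m$ and define $s_m=e_m=0$ and
\[
s_{n+1}=s_n+e_n,\qquad e_{n+1}=2^{-n}+3e_n/p_n.
\]
Then $e_n\le2^{2-n}$ and $s_n\le2^{2-m}$ for $n\ge m$. It suffices to prove the following by induction on $n$: for distinct $u,u'\in W_n$, subintervals of $u^{[m]}$ and $u'^{[m]}$ of lengths $a$ and $b$ have no common subsequence longer than $s_n(a+b)+e_n\ell_n$. This is clear for $n=m$.

Take distinct $w,w'\in W_{n+1}$ and a common subsequence of two such subintervals. Group its matched pairs of positions according to the pair of $n$-blocks containing them. The pairs of blocks which occur form a set which is weakly increasing in both coordinates. Hence there are at most $(a+b)/\ell_n+3$ of them. On each side, different groups span disjoint intervals. By the inductive hypothesis, the pairs of blocks with different labels contribute at most
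\[
s_n(a+b)+e_n(a+b+3\ell_n).
\]

The pairs of blocks with equal labels are the edges of a bipartite graph in which every matching is a chain. By Lemma \ref{lem:words} and K\H{o}nig's theorem, at most $2^{-n}p_n$ blocks cover all these edges. So they contribute at most $2^{-n}\ell_{n+1}$. Adding the two bounds completes the induction.
\end{proof}

\subsection{Isomorphisms between induced maps}

\begin{theorem}\label{thm:rigid}
Let $A,B\subset X$ have positive measure, and let $\psi$ be an isomorphism from $T_A$ to $T_B$. Then $\psi x$ lies on the $T$-orbit of $x$ for almost every $x\in A$.
\end{theorem}

\begin{proof}
For almost every $x\in A$, the formula $\psi(T^tx)=T^{\alpha_x(t)}\psi x$ defines an increasing bijection $\alpha_x$ from $\{t:T^tx\in A\}$ onto $\{t:T^t\psi x\in B\}$. By the ergodic theorem, $\alpha_x(t)/t\to\lambda=\mu(A)/\mu(B)$ as $|t|\to\infty$. Fix an integer $C\ge\lambda+1$, put
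\[
\eta=\frac{\mu(A)}{3(2C+1)},\qquad J=\lceil2/\eta\rceil,
\]
and choose $m$ with $2^{4-m}<2/J^2$. Since the maps $P_k$ generate, there are $k\ge m$ and a $W_m$-valued function $F$ such that
\[
A_0=\{x\in A:F(P_k(x))=(\psi x)_m(0)\}
\]
has measure greater than $\mu(A)/2$. From now on $n\ge\max\{k,J\}$.

For $u\in W_n$, let $F(u)\in W_m^{\ell_n}$ be the word formed by the values of $F\circ P_k$ along an $n$-block labelled $u$. Put
\[
L_n=\{(u,u'):\LCS(F(u),u'^{[m]})\ge\eta\ell_n\}.
\]
We claim that $L_n$ is sparse. If some $u$ were related to $J$ distinct labels, we would obtain $J$ sets of positions in $F(u)$, each of size at least $\eta\ell_n$. By Lemma \ref{lem:sep}, any two of them would share at most $2^{4-m}\ell_n$ positions. Their union would have at least
\[
J\eta\ell_n-\binom J2 2^{4-m}\ell_n>\ell_n
\]
elements, which is impossible.

Let $I$ be an $n$-block of $x$ and $I'$ an $n$-block of $\psi x$. Call $(I,I')$ \emph{heavy} if at least $\eta\ell_n$ times $t\in I$ satisfy $T^tx\in A_0$ and $\alpha_x(t)\in I'$. The labels of a heavy pair are related by $L_n$. Call $(I,I')$ \emph{aligned} if the $(n+1)$-blocks containing $I$ and $I'$ have the same label, and $I$ and $I'$ occupy the same place in them. Let $E_n$ be the set of $x\in A$ whose $n$-block containing $0$ belongs to a heavy pair that is not aligned.

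We estimate $\mu(E_n)$. Heavy pairs form a weakly increasing set, and each block belongs to at most $1/\eta$ of them. So any finite family of heavy pairs contains a chain comprising at least the fraction $\eta/2$ of the family. By Lemma \ref{lem:words}, a given pair of $(n+1)$-blocks therefore contains at most $(2/\eta)2^{-n}p_n$ heavy pairs that are not aligned.

As $M\to\infty$, the graph of $\alpha_x$ over $[-\ell_n,M+\ell_n]$ meets at most $(1+\lambda+o(1))M/\ell_{n+1}$ pairs of $(n+1)$-blocks. Each heavy pair accounts for at most $\ell_n$ times $t$ with $T^tx\in E_n$. The ergodic theorem now gives
\[
\mu(E_n)\le(1+\lambda)(2/\eta)2^{-n}.
\]
By the Borel--Cantelli lemma, almost every $x\in A$ lies in only finitely many $E_n$.

Fix a typical $x\in A$ and a large $n$, and let $I$ be the $n$-block of $x$ containing $0$. By the ergodic theorem, applied in both directions, at least $\mu(A)\ell_n/3$ times $t\in I$ satisfy $T^tx\in A_0$. Their images under $\alpha_x$ lie in $[-C\ell_n,C\ell_n]$, which meets at most $2C+1$ of the $n$-blocks of $\psi x$. One of these blocks, say $I'$, forms a heavy pair with $I$. This pair is aligned, because $x\notin E_n$. Setting $d_n=\min I'-\min I$, we get
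\begin{equation}\label{eq:dn}
P_{n+1}(T^{d_n}\psi x)=P_{n+1}(x),\qquad|d_n|\le(C+1)\ell_n.
\end{equation}

It remains to show that $d_n$ is eventually constant. By \eqref{eq:dn}, the points $T^{d_{n-1}}\psi x$ and $T^{d_n}\psi x$ have the same value of $P_n$ as $x$. Hence $d_{n-1}=d_n+e\ell_n$ for an integer $e$ with $|e|\le2(C+1)$. Suppose that $e\ne0$. Using \eqref{eq:dn} again, we see that one of two things happens:
\begin{itemize}
\item the time $e\ell_n$ lies outside the $(n+1)$-block of $x$ containing $0$;
\item it lies inside that block, and $x_n(e\ell_n)=x_n(0)$.
\end{itemize}
Given the label of this $(n+1)$-block, the position of $0$ in it is uniformly distributed. So, for fixed $e\ne0$, the first event has probability at most $|e|/p_n$. The second has probability at most $2^{-n}$, by Lemma \ref{lem:words} applied to the equality relation and the pairs $(i,i+e)$.

These bounds are summable. Hence, for almost every $x$, the sequence $d_n$ is eventually equal to some $d$. Then $P_n(T^d\psi x)=P_n(x)$ for all $n$, and so $T^d\psi x=x$.
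\end{proof}

\begin{theorem}\label{thm:tame}
For the automorphism $T$ constructed above, $T^f\cong T^g$ if and only if $f-g$ is a coboundary. Isomorphism on $[T]$ is Borel, and $T$ has zero entropy.
\end{theorem}

\begin{proof}
For almost every $x$, the points of $X^f$ lying over the orbit of $x$ form one $T^f$-orbit. Number them by $\Z$ in their order, giving the number $0$ to the first point which lies over $\{T^tx:t\ge0\}$. Replacing $x$ by $Tx$ decreases all numbers by $f(x)$. Number the points of $X^g$ in the same way.

Given a measurable $u\colon X\to\Z$, consider the rule which sends the point numbered $N$ in $X^f$ to the point numbered $N+u(x)$ in $X^g$. This rule is independent of the choice of $x$ in its orbit exactly when
\begin{equation}\label{eq:cob}
u(Tx)-u(x)=f(x)-g(x).
\end{equation}
If \eqref{eq:cob} holds, the rule defines a nonsingular conjugacy from $T^f$ to $T^g$. By ergodicity, it is an isomorphism.

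Conversely, let $\theta$ be an isomorphism from $T^f$ to $T^g$. There are levels $i,i'$ and sets $A,B$ of positive measure such that $\theta$ maps $A\times\{i\}$ onto $B\times\{i'\}$. This restriction is an isomorphism from $T_A$ to $T_B$. By Theorem \ref{thm:rigid}, the set of points $p\in X^f$ such that $p$ and $\theta p$ lie over the same $T$-orbit has positive measure. It is $T^f$-invariant, so it has full measure. Hence $\theta$ shifts the numbering by a measurable amount $u(x)$, and \eqref{eq:cob} follows.

The map $u\mapsto u\circ T-u$ on measurable integer-valued functions is continuous for convergence in measure. It is countable-to-one by ergodicity. So the coboundaries form a Borel set, and isomorphism on $[T]$ is Borel by Corollary \ref{cor:heights}. Finally, isomorphism on $\Aut$ is not Borel \cite{Hjo01}, so Theorem \ref{thm:reduction} forces $T$ to have zero entropy.
\end{proof}

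\section{Examples and applications}\label{sec:appl}

Isomorphism on $\Aut$ is complete analytic and cannot be classified by countable structures \cite{Hjo01,FW04}. Both properties pass along Borel reductions. In the other direction, the inclusion of a class in $\Aut$ is a reduction. Theorem \ref{thm:reduction} therefore has the following consequence.

\begin{corollary}
On every Kakutani class of positive entropy, and on the loosely Kronecker class, isomorphism is complete analytic and is not classifiable by countable structures. All these relations are Borel bireducible with one another and with isomorphism on $\Aut$.
\end{corollary}

Combining this with Corollary \ref{cor:heights}, we obtain a statement about a single system.

\begin{corollary}
Let $T$ be an ergodic automorphism which has positive entropy or is loosely Kronecker. Then $\{(f,g):T^f\cong T^g\}$ is not a Borel set.
\end{corollary}

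This applies to Bernoulli shifts, to K-automorphisms that are not loosely Bernoulli \cite{Fel76}, and to irrational rotations. For the system of Section \ref{sec:rigid}, the same set is Borel. Taking indicator functions as heights in Theorem \ref{thm:tame} also gives a complete description of when its induced maps are isomorphic.

\begin{corollary}
There is an ergodic automorphism $T$ such that $T_A\cong T_B$ if and only if $1_A-1_B$ is a coboundary.
\end{corollary}

\begin{remark}
We have not determined which zero entropy classes have a Borel isomorphism relation. Also, the systems $\Theta(T)$ have an odometer factor. So our argument does not decide the complexity of isomorphism among the K-automorphisms in a given class.
\end{remark}

\appendix
\section{The Thue--Morse cocycle}

\begin{proof}[Proof of Lemma \ref{lem:morse}]
In both parts $|F|$ is invariant under the odometer, so we may assume that $|F|=1$. Translation is continuous in measure. Hence $F(x+2^k)/F(x)\to1$ in probability as $k\to\infty$.

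Write $\lfloor x/2^k\rfloor$ for the dyadic integer obtained by deleting the first $k$ digits of $x$. The sum of $\varphi$ over $x,x+1,\ldots,x+2^k-1$ is the parity of the number of digits in which $x$ and $x+2^k$ differ. This equals $\varphi(u)$, where $u=\lfloor x/2^k\rfloor$. Moreover, $\varphi(u)\equiv1+v_2(u+1)\pmod 2$, where $v_2$ is the dyadic valuation. In particular, $\varphi(u)=1$ with probability $2/3$.

For part \eqref{m:1}, the equation would give $F(x+2^k)/F(x)=\lambda^{2^k}(-1)^{\varphi(u)}$. This takes two opposite values with probabilities $1/3$ and $2/3$, so it cannot tend to $1$.

For part \eqref{m:2}, write $\lfloor(x+a)/2^k\rfloor=u+b$. Here $b$ is $\lfloor a/2^k\rfloor$ plus the carry into digit $k$, so $b$ is independent of $u$. The equation for $F$ shows that the probability of $\varphi(u+b)\ne\varphi(u)$ tends to $0$.

If $b$ is odd, exactly one of $u+1$ and $u+b+1$ is even, and its valuation is odd with probability $2/3$. Thus, given that $b$ is odd, we have $\varphi(u+b)\ne\varphi(u)$ with probability $2/3$.

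Suppose that $a\notin\Z$. Then $a_k\ne a_{k-1}$ for infinitely many $k$. For such $k$, on the event $x_{k-1}=a_{k-1}$ the carry into digit $k$ equals $a_{k-1}$, and so $b$ is odd. Hence $\varphi(u+b)\ne\varphi(u)$ with probability at least $1/3$ for infinitely many $k$, a contradiction.
\end{proof}

\end{document}
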